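\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Dead cores are almost mean convex]{Dead cores of semilinear elliptic equations are almost mean convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero set of nonnegative solutions of $\Delta u=f(u)$ when the strong minimum principle fails. For every $f\ge0$ we prove that this set minimizes perimeter from the outside, up to a volume term whose coefficient depends only on the dimension. Thus the mean curvature of the free boundary has a universal lower bound. For $n\ge3$ this appears to be new even for the classical obstacle problem. For every nondecreasing $f$ the free boundary is rectifiable and its $\Ha^{n-1}$-measure is universally bounded. In the plane it is a Lipschitz graph wherever the zero set is not thin, and it may have corners. The proofs rest on a differential form of Julin's generalized Harnack inequality with sharp leading term.
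\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the zero set of nonnegative solutions of
\begin{equation}\label{pde}
\Delta u=f(u)\qquad\text{in }\{u>0\}.
\end{equation}
The dimension is $n\ge2$, and $f:(0,\infty)\to[0,\infty)$ is a locally bounded Borel function which is integrable near the origin. We impose no continuity or growth condition, and we assume monotonicity only where we say so. We set
\[
F(t)=\int_0^tf(s)\,ds,\qquad \psi(t)=\int_0^t\frac{ds}{\sqrt{2F(s)}}.
\]
A \emph{solution} in an open set $\Omega$ is a nonnegative function $u\in C^1(\Omega)$ which satisfies \eqref{pde} in the sense of distributions. Its \emph{dead core} is $Z=\{u=0\}$ and its \emph{free boundary} is $\Gamma=\Omega\cap\partial\{u>0\}$.

For nondecreasing $f$, Julin \cite{Ju} proved that solutions in $B_2$ satisfy
\begin{equation}\label{julin}
\int_{\inf_{B_1}u}^{\sup_{B_1}u}\frac{dt}{\sqrt{F(t)}+t}\le C
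\end{equation}
with $C$ independent of $u$ and $f$. His theorem also covers divergence form operators with measurable coefficients; see \cite{SS,GM} for later developments. If $\psi=\infty$, then \eqref{julin} quantifies the strong minimum principle of V\'azquez and Pucci--Serrin \cite{Va,PS}. If $\psi$ is finite, dead cores do occur \cite{Di}. Then \eqref{julin} limits the growth of $u$ away from $Z$, but it says little about the shape of $Z$. We ask whether this shape is also governed by constants which do not depend on $f$. Our main theorem says that it is.

\begin{theorem}\label{main}
There are constants $C$ and $\Lambda$, depending only on $n$, with the following property. If $u$ is a solution in $B_2$, then $\Per(Z,B(x,r))\le Cr^{n-1}$ for every ball $B(x,r)\subset B_1$, and
\begin{equation}\label{outmin}
\Per(Z,B_1)\le\Per(E,B_1)+\Lambda\,|E\setminus Z|
\end{equation}
for every measurable set $E\supset Z$ with $E\setminus Z\Subset B_1$.
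\end{theorem}

Inequality \eqref{outmin} is the weak form of a lower bound on the mean curvature. Suppose that $u$ is a solution in $\Omega$ and that near $x\in\Gamma$ the set $Z$ is a $C^2$ domain. Let $H$ be the sum of the principal curvatures of its boundary, counted positive for convex sets. Then scaling and the first variation give
\begin{equation}\label{curv}
H(x)\ge-\frac{C(n)}{\dist(x,\partial\Omega)},
\end{equation}
however close $x$ is to a singular point of $\Gamma$. For solutions in $\R^n$ the dead core minimizes perimeter from the outside with no volume term.

The case $f\equiv1$ is the obstacle problem. In the plane, one-sided curvature bounds for this problem were found by Schaeffer \cite{Sc}, and in sharp form by Gustafsson and Sakai \cite{GS1}. In \cite{GS2} the latter authors obtained partial results on an inner ball condition in higher dimensions. We do not prove that condition, which concerns the individual principal curvatures. To our knowledge, however, \eqref{curv} is the first curvature bound for $n\ge3$ which holds for all local solutions, uniformly up to the singular set.

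We apply Theorem \ref{main} and its proof to two classical problems.
\begin{itemize}
\item[(i)] \textbf{Size}. Does $\Gamma$ have locally finite $\Ha^{n-1}$-measure?
\item[(ii)] \textbf{Regularity}. Is $\Gamma$ a graph near the points where $Z$ is thick?
\end{itemize}

Problem (i) was solved for the obstacle problem by Brezis--Kinderlehrer and Caffarelli \cite{BK,Ca2}, and for minimizers with $f$ a power by Phillips \cite{Ph}; see also \cite{AP,FP}. The results known to us all require $f$ to resemble a power near the origin. We need only
\begin{equation}\label{gamma}
tf(t)\ge\gamma F(t)\qquad\text{for all }t>0\text{ and some }\gamma\in(0,1].
\end{equation}
Every nondecreasing $f$ satisfies this with $\gamma=1$. The singular powers $t^{\gamma-1}$ are also included, and $u$ need not be a minimizer.

\begin{theorem}\label{size}
Assume \eqref{gamma} and let $u$ be a solution in $B_2$. Then $\Gamma\cap B_1$ is countably $(n-1)$-rectifiable and
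\[
\Ha^{n-1}(\Gamma\cap B(x,r))\le C(n,\gamma)\,r^{n-1}\qquad\text{for every }B(x,r)\subset B_1.
\]
For $\Ha^{n-1}$-almost every $x_0\in\Gamma\cap B_1$ there is a unit vector $e$ such that $\psi(u(x_0+rx))/r$ converges locally uniformly, as $r\to0$, either to $\la x,e\ra_+$ or to $|\la x,e\ra|$.
\end{theorem}

For the obstacle problem, (ii) is answered by Caffarelli's alternative \cite{Ca1}. Flat free boundaries are known to be regular for powers \cite{AP}, and for a class of oscillating nonlinearities with power-type bounds \cite{AKS}. In the plane we obtain the alternative for every monotone $f$. We also show that flatness does not imply $C^1$ regularity in this generality.

\begin{theorem}\label{plane}
There are absolute constants $A,r_1>0$ with the following property. Let $n=2$, let $f$ be nondecreasing and let $u$ be a solution in $B_2$. Then at every $x_0\in\Gamma\cap B_1$ one of the following holds.
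\begin{itemize}
\item[(a)] Near $x_0$, in suitable coordinates, $Z=\{x_2\le\phi(x_1)\}$ with $\phi$ Lipschitz and semiconcave.
\item[(b)] For every $r\le r_1$ the set $Z\cap B(x_0,r)$ lies in a strip of width $Ar^{3/2}$.
\end{itemize}
In case \emph{(a)} the function $\phi$ is $C^1$ provided that
\begin{equation}\label{visc}
\liminf_{t\to0}\frac{\psi(t)f(t)}{\sqrt{F(t)}}<\infty.
\end{equation}
If instead $f(t)=t\log^p(1/t)$ near the origin, with $p>2$, then there are solutions in small discs whose free boundary is arbitrarily flat and has a corner at a point of type \emph{(a)}.
\end{theorem}

These theorems come from the following estimate.

\begin{theorem}\label{grad}
If $u$ is a solution in $B(x,R)$, then at the point $x$
\[
|Du|^2\le2F(u)+\frac{C}{R}\int_0^u\sqrt{F(t)}\,dt+\frac{C}{R^2}u^2,
\]
where $C$ depends only on $n$. In particular, $|Du|\le\sqrt{2F(u)}+Cu/R$.
\end{theorem}

Integration along segments returns \eqref{julin} for the Laplacian. For $f\equiv0$ we get the Cheng--Yau estimate \cite{CY}, and for $R=\infty$ we get Modica's inequality \cite{Mo}. The function $|Du|^2-2F(u)$ is a classical tool \cite{Sp}. It has been bounded locally for particular nonlinearities, for example in \cite{Ph,AP,HT}. What matters here is that the constant in front of $2F$ is exactly one and that the error has the right size for every $f$.

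Let us comment on sharpness. For $f\equiv1$ there is a radial solution in $\R^n\setminus\{0\}$ with $Z=\{|x|\ge R\}$. It shows that neither \eqref{curv} nor the middle term in Theorem \ref{grad} can be improved in order of magnitude. The corners in Theorem \ref{plane} rule out an upper curvature bound. Unlike \eqref{julin}, the curvature bound fails for measurable coefficients. Indeed, if $U''=f(U)$ and $\phi$ is any Lipschitz function, then $U(x_n-\phi(x'))$ solves a uniformly elliptic equation $\diver(A(x)Du)=f(u)$. We leave open whether flat free boundaries are Lipschitz for every monotone $f$ when $n\ge3$.

Here is the idea of the proof. Suppose for a moment that $|Du|^2\le2F(u)$ holds with no error. Then $v=\psi(u)$ is $1$-Lipschitz and
\[
\Delta v=\frac{f(u)}{\sqrt{2F(u)}}\,(1-|Dv|^2)\ge0.
\]
The right hand side is locally integrable, whereas $f/F$ is not integrable at the origin. This forces $|Dv|$ to be close to one on suitable level sets near $\Gamma$, so that $Dv$ calibrates $Z$ from the outside. A gradient bound leads to mean convexity in a similar way for homogeneous solutions of the Bernoulli problem \cite{CJK}.

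For local solutions we replace $\psi^{-1}$ by a one-dimensional profile with a drift, in the spirit of Kr\"oger \cite{Kr}. The main difficulty is the localization. A cut-off function produces a term containing $f(u)$, and this cannot be estimated in terms of $F(u)$. We choose the profile so that it produces a larger multiple of $f(u)$ with the opposite sign.

Section 2 collects the facts we need from measure theory. Theorem \ref{grad} is proved in Section 3. In Section 4 we turn it into estimates for the level sets, and in Section 5 we prove Theorems \ref{main}--\ref{plane}.

\section{Preliminaries}

We write $B(x,r)$ for open balls and $B_r=B(0,r)$. The perimeter of $E$ in an open set $V$ is $\Per(E,V)$, and $\Per(E)=\Per(E,\R^n)$. The rescaled function $u(x_0+rx)$ solves \eqref{pde} with $r^2f$ in place of $f$. This preserves \eqref{gamma} and monotonicity.

Since $f$ is locally bounded, a solution belongs to $W^{2,q}_{loc}(\{u>0\})$ for every $q<\infty$. We shall compose $u$ with functions which are locally Lipschitz or locally $C^{1,1}$. The usual chain rules hold almost everywhere, because $Du=0$ almost everywhere on the preimage of a null set.

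We use the following results.
\begin{itemize}
\item[(M1)] If $\beta\in L^1_{loc}$, then $r^{1-n}\int_{B(x,r)}|\beta|\to0$ as $r\to0$ for $\Ha^{n-1}$-almost every $x$; see \cite{EG}.
\item[(M2)] Let $E$ have locally finite perimeter. At $\Ha^{n-1}$-almost every point where neither $E$ nor its complement has density zero, the blow-ups of $E$ converge in $L^1_{loc}$ to a half-space. This is due to De Giorgi and Federer; see \cite{AFP}.
\item[(M3)] Let $\sigma$ be a Radon measure and let $\Theta(x)=\lim_{r\to0}\sigma(B(x,r))/(\omega_{n-1}r^{n-1})$. If $\Theta$ exists and is positive and finite $\sigma$-almost everywhere, then $\sigma$ is concentrated on a countably $(n-1)$-rectifiable set and has a unique flat blow-up at $\sigma$-almost every point \cite{Pr}. If $\Theta\ge1$ on a Borel set $S$, then $\Ha^{n-1}(S)\le\sigma(S)$; see \cite{AFP}.
\end{itemize}

\section{Estimates for the gradient}

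Let $u$ be a solution and set
\[
P=|Du|^2-2F(u).
\]
This function is continuous and vanishes on $Z$. Where $Du\ne0$ we write $\nu=Du/|Du|$. We begin with the classical differential inequality for $P$ and check that it needs no regularity of $f$.

\begin{lemma}\label{bochner}
We have $P\in W^{2,q}_{loc}(\{u>0\})$ for every $q<\infty$. Almost everywhere in $\{u>0,\,Du\neq0\}$,
\[
\Delta P\ge2f(u)\frac{P_\nu}{|Du|}+c_n\frac{P_\nu^2}{|Du|^2},\qquad c_n=\frac{n}{2(n-1)}.
\]
\end{lemma}

\begin{proof}
We have $DP=2(D^2u\,Du-\Delta u\,Du)$. The identity
\[
\diver(D^2w\,Dw-\Delta w\,Dw)=|D^2w|^2-(\Delta w)^2
\]
holds for smooth $w$, and by approximation for $w=u$. Hence $\Delta P=2(|D^2u|^2-f(u)^2)\in L^q_{loc}$, which gives the regularity.

Put $\xi=u_{\nu\nu}-f(u)=P_\nu/(2|Du|)$. The trace of $D^2u$ on $\nu^\perp$ is $-\xi$. Therefore $|D^2u|^2\ge(f(u)+\xi)^2+\xi^2/(n-1)$, and the inequality follows.
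\end{proof}

Fix a number $a=a(n)$ with
\[
1<a<2c_n.
\]
For $k,\delta>0$ let $g_k$ be the solution of
\begin{equation}\label{ode}
g_k'=k\sqrt{2F+a\,g_k}\quad\text{on }[0,\infty),\qquad g_k(0)=\delta.
\end{equation}
For $\theta\ge1$ the function $\theta^2g_k$ is a supersolution of the equation for $g_{\theta k}$. Comparison of ordinary differential equations thus gives
\begin{equation}\label{gprop}
g_k\le g_{\theta k}\le\theta^2g_k,\qquad g_k(t)\ge\max\{\delta,\,k^2t^2/4\}.
\end{equation}

The next lemma is the key step. The condition $a>1$ handles the terms which contain $f$, and the condition $a<2c_n$ handles the others.

\begin{lemma}\label{improve}
There is $\eps=\eps(n)>0$ with the following property. If $u$ is a solution in a neighbourhood of $\bar B(x_0,1/k)$ and $P\le(1+\eps)g_k(u)$ in this ball, then $P(x_0)<g_k(u(x_0))$.
\end{lemma}

\begin{proof}
Write $g=g_k(u)$ and suppose that $P\ge g$ at $x_0$. Let
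\[
\zeta(x)=c+2\eps k^2|x-x_0|^2,
\]
where $c$ is the smallest number for which $P\le\zeta g$ in the closed ball. Then $c\ge1$, and $P=\zeta g$ at some point $\bar x$. By assumption $1\le\zeta(\bar x)\le1+\eps$, so $\bar x$ is an interior point. Since $P(\bar x)\ge\delta$, we have $u(\bar x)>0$ and $Du(\bar x)\ne0$.

Put $q=|Du|$ and $h=\sqrt{2F(u)+ag}$. By \eqref{ode},
\[
g_k'(u)=kh,\qquad g_k''(u)=\frac{kf(u)}{h}+\frac{ak^2}{2}.
\]
Hence Lemma \ref{bochner} gives, almost everywhere near $\bar x$,
\[
\Delta(P-\zeta g)\ge f(u)\,I_1+I_2,
\]
where
\[
I_1=\frac{2P_\nu}{q}-\zeta k\Bigl(\frac{q^2}{h}+h\Bigr),\qquad
I_2=c_n\frac{P_\nu^2}{q^2}-\frac a2\,\zeta k^2q^2-2khq|D\zeta|-g\Delta\zeta.
\]
Both $I_1$ and $I_2$ are continuous near $\bar x$, because $P$ is $C^1$ there.

We evaluate them at $\bar x$, where
\[
P_\nu=\zeta khq+g\zeta_\nu,\qquad q^2=2F(u)+\zeta g,\qquad|D\zeta|\le4\eps k,\qquad\Delta\zeta=4n\eps k^2.
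\]
If $1+\eps<a$, then $g\le q^2\le h^2\le aq^2$ and $h^2-q^2=(a-\zeta)g$. It follows that
\[
I_1=\zeta k\,\frac{h^2-q^2}{h}+\frac{2g\zeta_\nu}{q}\ge\frac{kg}{q}\Bigl(\frac{a-1-\eps}{\sqrt a}-8\eps\Bigr).
\]
Moreover $P_\nu/q\ge(1-4\eps)kq$, and so
\[
I_2\ge k^2q^2\Bigl(c_n(1-4\eps)^2-\frac a2(1+\eps)-8\sqrt a\,\eps-4n\eps\Bigr).
\]
Both expressions are positive when $\eps=\eps(n)$ is small. Since $f\ge0$, we conclude that $\Delta(P-\zeta g)>0$ almost everywhere in a neighbourhood of $\bar x$. This is impossible, because $P-\zeta g$ has a maximum at $\bar x$.
\end{proof}

As $\delta\downarrow0$, the functions $g_k$ decrease to a solution of \eqref{ode} with $\delta=0$. We denote it by $g_k^0$. It still satisfies \eqref{gprop}.

\begin{proposition}\label{Pbound}
There is $K=K(n)\ge1$ such that $P(x)\le g^0_{K/R}(u(x))$ whenever $u$ is a solution in $B(x,R)$.
\end{proposition}

\begin{proof}
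By \eqref{gprop} we may shrink the ball $B=B(x,R)$ slightly and assume that $u$ is a solution near $\bar B$. Fix $\delta>0$ and let $d(y)=\dist(y,\partial B)$. Call $N$ \emph{admissible} if
\[
P(y)\le g_{N/d(y)}(u(y))\qquad\text{for all }y\in B.
\]
Since $P$ is continuous and vanishes on $Z$, there is $\tau>0$ such that $P\le\delta$ in $\bar B\cap\{u\le\tau\}$. By \eqref{gprop}, all large $N$ are therefore admissible.

Let $\theta^4=1+\eps$ and $K=\theta^2/(\theta-1)$. We show that if $N\ge K$ is admissible, then so is $N/\theta$. Fix $y\in B$ and put $k=N/(\theta d(y))$. For $|z-y|\le1/k$ we have $d(z)\ge d(y)/\theta$, that is, $N/d(z)\le\theta^2k$. Hence
\[
P\le g_{\theta^2k}(u)\le(1+\eps)g_k(u)\qquad\text{in }\bar B(y,1/k).
\]
Lemma \ref{improve} gives $P(y)\le g_k(u(y))$, as required.

After finitely many steps we find that $K$ is admissible. It remains to take $y=x$ and let $\delta\to0$.
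\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{grad}}]
The function $g=g_k^0$ is increasing, so \eqref{ode} gives
\[
g(t)\le k\int_0^t\sqrt{2F}\,ds+kt\sqrt{a\,g(t)}.
\]
By Young's inequality, $g(t)\le2k\int_0^t\sqrt{2F}\,ds+ak^2t^2$. The first estimate now follows from Proposition \ref{Pbound}. The second follows from the first, because $\int_0^u\sqrt F\,dt\le u\sqrt{F(u)}$.
\end{proof}

\section{Estimates for level sets}

In this section $u$ is a solution in $B_2$ whose free boundary meets $B_{3/2}$. Set
\[
g=g^0_{2K},\qquad Q=\sqrt{2F+g},\qquad\Lambda=K\sqrt a\ge1,\qquad s(t)=\int_0^t\frac{d\tau}{Q(\tau)}.
\]
By Proposition \ref{Pbound} and \eqref{ode},
\begin{equation}\label{Qprop}
|Du|\le Q(u)\ \text{ in }B_{3/2},\qquad QQ'=f+\frac{g'}2,\qquad0\le g'\le2\Lambda Q.
\end{equation}
Integrating the first inequality along a segment which joins a point of $\{u>0\}$ to the nearest zero, we see that $s(t)$ is finite. The function
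\[
v=s(u)
\]
is therefore $1$-Lipschitz in $B_{3/2}$, and its zero set is $Z$. In $\{u>0\}\cap B_{3/2}$ the chain rule gives
\begin{equation}\label{veq}
\Delta v=\beta-\kappa|Dv|^2,\qquad\beta=\frac{f(u)}{Q(u)}(1-|Dv|^2)\ge0,\qquad\kappa=\frac{g'(u)}{2Q(u)}\in[0,\Lambda].
\end{equation}
We put $\beta=\kappa=0$ on $Z$.

Since $Q$ is increasing, we have $t\le s(t)Q(t)$ and $g(t)\le2\Lambda tQ(t)\le2\Lambda s(t)Q(t)^2$. Thus
\begin{equation}\label{compare}
(1-2\Lambda s)\,Q^2\le2F\le Q^2.
\end{equation}
In particular, $\psi$ is finite and $s(t)/\psi(t)\to1$ as $t\to0$.

We first record a Caccioppoli inequality whose right hand side involves neither $f$ nor the size of $u$.

\begin{lemma}\label{caccio}
Let $\vphi\ge0$ be Lipschitz with compact support in $B_{3/2}$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz, nondecreasing and zero near the origin. Then
\begin{equation}\label{cacc}
\int\vphi\,\bigl(\chi'(u)Q(u)|Dv|^2+\chi(u)\beta\bigr)\,dx\le\int_{\{u>0\}}(|D\vphi|+\Lambda\vphi)\,dx.
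\end{equation}
Moreover, in $B_{3/2}$ we have $\Delta v=(\beta-\kappa|Dv|^2)\,dx+\sigma$, where $\sigma\ge0$ is a measure on $\Gamma$ and
\begin{equation}\label{mass}
\int\vphi\,d\sigma+\int\vphi\beta\,dx\le\int_{\{u>0\}}(|D\vphi|+\Lambda\vphi)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{veq} with $\vphi\chi(u)$ gives
\[
\int\vphi\chi'(u)Q(u)|Dv|^2\,dx=-\int\chi(u)\bigl(\la Dv,D\vphi\ra+\vphi(\beta-\kappa|Dv|^2)\bigr)\,dx.
\]
This implies \eqref{cacc}. Now let $\chi$ increase to the characteristic function of $(0,\infty)$. By \eqref{cacc}, $\beta$ is locally integrable. The right hand side above converges to the action on $\vphi$ of the distribution $\sigma=\Delta v-(\beta-\kappa|Dv|^2)\,dx$, which is therefore nonnegative. It vanishes off $\Gamma$, and \eqref{mass} is the limit of \eqref{cacc}.
\end{proof}

The main result of this section is the following trace inequality. The constant in front of $|D\vphi|$ is exactly one.

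\begin{proposition}\label{trace}
The set $Z$ has locally finite perimeter in $B_{3/2}$, and for $\vphi$ as above
\[
\int\vphi\,d|D\mathbf 1_Z|\le\int_{\{u>0\}}(|D\vphi|+\Lambda\vphi)\,dx.
\]
\end{proposition}

\begin{proof}
By \eqref{Qprop} we have $(\log Q)'\le f/Q^2+\Lambda/Q$. Since $Q(0)=0$ and $1/Q$ is integrable near the origin,
\[
\int_0^t\frac{f}{Q^2}\,d\tau=\infty\qquad\text{for every }t>0.
\]
Hence we can choose $t_j\in(0,1/j)$ such that $J_j=\int_{t_j}^{1/j}f/Q^2\,d\tau\ge j$. Define $\chi_j$ by
\[
\chi_j(0)=0,\qquad\chi_j'=\frac{f}{J_jQ^2}\,\mathbf 1_{(t_j,1/j)}.
\]
Then $\chi_j(u)\to\mathbf 1_{\{u>0\}}$ pointwise, and
\[
|D\chi_j(u)|\le\chi_j'(u)Q(u)\le\chi_j'(u)Q(u)|Dv|^2+\frac{\beta}{j}.
\]
By \eqref{cacc} and \eqref{mass},
\[
\int\vphi|D\chi_j(u)|\,dx\le\Bigl(1+\frac1j\Bigr)\int_{\{u>0\}}(|D\vphi|+\Lambda\vphi)\,dx.
\]
The claim follows from the lower semicontinuity of the total variation.
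\end{proof}

So far we have only used $f\ge0$. The further hypotheses on $f$ enter through the next lemma. Put $r_0=1/(8\Lambda)$.

\begin{lemma}\label{nondeg}
Assume \eqref{gamma}. Then in $B_{3/2}$
\begin{equation}\label{beta}
\beta\ge\frac{\gamma}{4v}(1-|Dv|^2)\qquad\text{where }0<v\le2r_0.
\end{equation}
There is $c=c(n,\gamma)\in(0,1)$ such that
\begin{equation}\label{growth}
\max_{\bar B(x,r)}v\ge cr\qquad\text{for all }x\in\overline{\{u>0\}}\cap B_{5/4}\text{ and }r\le r_0.
\end{equation}
If $f$ is nondecreasing, then $W=v^2/2$ satisfies
\begin{equation}\label{obst}
\Delta W\ge1-\Lambda v\qquad\text{in }\{u>0\}\cap B_{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $s(t)\le2r_0$, then \eqref{gamma} and \eqref{compare} give
\[
\frac{s(t)f(t)}{Q(t)}\ge\frac{tf(t)}{Q(t)^2}\ge\frac{\gamma F(t)}{Q(t)^2}\ge\frac\gamma4.
\]
This proves \eqref{beta}. Consequently, where $0<v\le2r_0$,
\[
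\Delta(v^2)\ge\frac\gamma2(1-|Dv|^2)+(2-2\Lambda v)|Dv|^2\ge\frac\gamma2.
\]

For \eqref{growth} we use the usual argument from \cite{Ca1}. We may assume that $u(x)>0$ and that $v\le2r_0$ in $B(x,r)$. The function $v(y)^2-\frac{\gamma}{4n}|y-x|^2$ is subharmonic in $B(x,r)\cap\{u>0\}$, positive at $x$ and negative on $Z$. Hence it is positive somewhere on $\partial B(x,r)$, which gives \eqref{growth}.

If $f$ is nondecreasing, then by \eqref{Qprop}
\[
Q(t)=\int_0^t\frac{f+g'/2}{Q}\,d\tau\le\bigl(f(t)+\Lambda Q(t)\bigr)s(t).
\]
Thus $vf(u)/Q(u)\ge1-\Lambda v$, and \eqref{veq} yields
\[
\Delta W\ge(1-\Lambda v)(1-|Dv|^2)-\Lambda v|Dv|^2+|Dv|^2=1-\Lambda v.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}

We may assume that $\Gamma$ meets $B_{3/2}$, and we keep the notation of Section 4.

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
The perimeter bound follows from Proposition \ref{trace} with a cut-off function supported in $B(x,5r/4)$.

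To prove \eqref{outmin} we may assume that $\Per(E,B_1)<\infty$. Let $G=E\cap B_1$ and let $\vphi_j$ be mollifications of $\mathbf 1_G$. By the product rule and Proposition \ref{trace},
\[
|D(\vphi_j\mathbf 1_Z)|(\R^n)\le\int_Z|D\vphi_j|\,dx+\int\vphi_j\,d|D\mathbf 1_Z|\le\int|D\vphi_j|\,dx+\Lambda\int_{\{u>0\}}\vphi_j\,dx.
\]
Letting $j\to\infty$ we obtain $\Per(Z\cap B_1)\le\Per(G)+\Lambda|E\setminus Z|$. The sets $E$ and $Z$ agree near $\partial B_1$, so the contributions of $\partial B_1$ to the two perimeters cancel.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{size}}]
Let $B(x,r)\subset B_1$ and $\eps\le\min\{r,r_0\}/10$. Take $\vphi$ equal to one in $B(x,9r/8)$ and supported in $B(x,5r/4)$. Using \eqref{cacc} with $\chi$ tending to $\min\{s/\eps,1\}$, we get
\[
\int_{\{0<v<\eps\}}\vphi|Dv|^2\,dx\le C\eps r^{n-1}.
\]
By \eqref{beta} and \eqref{mass}, the same bound holds with $1-|Dv|^2$ in place of $|Dv|^2$. Adding the two gives
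\[
|\{0<v<\eps\}\cap B(x,9r/8)|\le C\eps r^{n-1}.
\]
By \eqref{growth} and the Lipschitz bound, every ball $B(z,\eps)$ with $z\in\Gamma\cap B_1$ contains a ball of radius $c\eps/2$ which lies in $\{0<v<\eps\}$. Hence at most $C(r/\eps)^{n-1}$ disjoint balls of radius $\eps$ can be centred on $\Gamma\cap B(x,r)$. This proves the measure bound. It also shows that $\{u>0\}$ has positive lower density at every point of $\Gamma\cap B_1$.

Now let $x_0\in\Gamma\cap B_1$ be a point where (M1) holds for $\beta$. Put $v_r(x)=v(x_0+rx)/r$, and let $v_0$ be a locally uniform limit of $v_r$ along a sequence $r\to0$. On compact subsets of $\{v_0>0\}$, both $\Delta v_r$ and $1-|Dv_r|^2$ tend to zero in $L^1$, by \eqref{veq} and \eqref{beta}. So $v_0$ is harmonic there. For $\vphi\in C_0^\infty(\{v_0>0\})$ we also have
\[
\int\vphi|Dv_r|^2\,dx=-\int v_r\bigl(\la Dv_r,D\vphi\ra+\vphi\Delta v_r\bigr)\,dx\longrightarrow\int\vphi|Dv_0|^2\,dx,
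\]
and therefore $|Dv_0|=1$ in $\{v_0>0\}$.

A harmonic function whose gradient has constant length is locally affine. Consequently each component of $\{v_0>0\}$ is a half-space, on which $v_0$ is the distance to the boundary. Since $v_0(0)=0$, either $v_0=|\la x,e\ra|$ for some unit vector $e$, or $v_0$ vanishes on an open set.

By \eqref{growth}, every compact subset of the interior of $\{v_0=0\}$ lies in the rescaled dead core when $r$ is small along the sequence. So if the second case occurs for some sequence, then $Z$ has positive upper density at $x_0$. By (M2), apart from an $\Ha^{n-1}$-null set of points $x_0$, the blow-ups of $Z$ then converge to a half-space $\{\la x,e\ra\le0\}$. In that case every limit $v_0$ equals $\la x,e\ra_+$.

Thus at $\Ha^{n-1}$-almost every $x_0\in\Gamma\cap B_1$, either $v_r\to\la x,e\ra_+$, or every limit has the form $|\la x,e\ra|$. The absolutely continuous part of $\Delta v_r$ tends to zero in $L^1_{loc}$, so the blow-ups of $\sigma$ converge to $\Delta v_0$. Hence $\sigma$ has density $\Theta(x_0)=1$ in the first case and $\Theta(x_0)=2$ in the second. A similar description with multiplicity two is known for the Bernoulli problem \cite{KW}.

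By \eqref{mass} we have $\sigma(B(x,r))\le Cr^{n-1}$, so $\sigma$ does not charge $\Ha^{n-1}$-null sets. It now follows from (M3) that $\Gamma\cap B_1$ is countably rectifiable, and that at almost every point the vector $\pm e$ does not depend on the sequence. Finally, $v$ may be replaced by $\psi(u)$ because $s(t)/\psi(t)\to1$.
\end{proof}

In the plane, the Lipschitz bound and \eqref{obst} together make $Z$ almost convex. We write $A$ and $r_1$ for the constants of Theorem \ref{plane}, which are chosen in the course of the proof.

\begin{lemma}\label{hull}
Let $n=2$ and let $f$ be nondecreasing. There is an absolute constant $C_1$ with the following property. Let $S\subset Z\cap B_{9/8}$ have diameter at most $d\le2r_1$. If the convex hull of $S$ contains $B(y,\rho)$ and $\rho>C_1d^{3/2}$, then $B(y,\rho-C_1d^{3/2})\subset Z$.
\end{lemma}

\begin{proof}
Take two points of $S$ at distance $l\le d$, and choose coordinates in which they are $(\pm l/2,0)$. In the rectangle $\{|x_1|<l/2,\ |x_2|<1/4\}$ consider
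\[
w=W-\frac{x_2^2}{2}.
\]
Since $v$ is $1$-Lipschitz, $w\le0$ on the vertical sides and $w\le l^2/8$ on the horizontal sides. Where $w>0$ we have $v>0$, and \eqref{obst} gives $\Delta w\ge-\Lambda\sqrt{x_2^2+l^2}$. The function
\[
\bar w=\Lambda\,(l^2-x_1^2)\sqrt{x_2^2+l^2}
\]
is positive, dominates $w$ on the boundary, and satisfies $\Delta\bar w\le-\Lambda\sqrt{x_2^2+l^2}$. Hence $w\le\bar w$. In particular, $W\le\Lambda d^3$ on the segment between the two points.

Every point of the convex hull of $S$ lies in a triangle with vertices in $S$. If $r_1$ is small, then $W$ is subharmonic in this triangle by \eqref{obst}. Therefore $v\le Cd^{3/2}$ in the whole convex hull, and the claim follows from \eqref{growth}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{plane}}]
\emph{The alternative.} Suppose that (b) fails for some $r\le r_1$. A planar convex set of minimal width $l$ contains a disc of radius $l/3$. So if $A$ is large, Lemma \ref{hull} gives a disc
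\[
B(z,\rho_0)\subset Z\cap B(x_0,r),\qquad\rho_0=\frac A4\,r^{3/2}.
\]
Fix $x\in Z\cap B(x_0,r)$ and write $B^\tau(\rho)=B(x+\tau(z-x),\tau\rho)$. Suppose that $B^{2^{-j}}(\rho_j)\subset Z$. Apply Lemma \ref{hull} to the union of this disc and $\{x\}$, which has diameter at most $2^{1-j}r$. We obtain
\[
B^\tau(\rho_{j+1})\subset Z\quad\text{for }2^{-j-1}\le\tau\le2^{-j},\qquad\rho_{j+1}=\rho_j-C2^{-j/2}r^{3/2}.
\]
If $A$ is large, then $\rho_j\ge\rho_0/2$ for all $j$. By induction, $Z$ contains the cone with vertex $x$ over $B(z,\rho_0/2)$.

For $x$ near $x_0$ these cones contain translates of one fixed truncated cone with axis $z-x_0$. Hence near $x_0$ the set $Z$ is the subgraph of a Lipschitz function $\phi$. Using \eqref{outmin} with the competitors $\phi+\eps\eta$, $\eta\ge0$, and letting $\eps\to0$, we get
\[
\Bigl(\frac{\phi'}{\sqrt{1+\phi'^2}}\Bigr)'\le\Lambda
\]
in the sense of distributions. Since $\phi'$ is bounded, $\phi$ is semiconcave. This proves (a).

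\smallskip
\emph{No corners under \eqref{visc}.} A differentiable semiconcave function is $C^1$, so it suffices to exclude a convex corner. Suppose that there is one, and take it as the origin. The tangent cone of $Z$ there is $T=\{\ell_1\le0,\ \ell_2\le0\}$, where $\ell_1\ne\pm\ell_2$ are linear functions of unit slope.

By \eqref{visc} there are $t_j\to0$ and $M$ such that $s_j=s(t_j)$ satisfies $s_jf(t_j)\le MQ(t_j)$. Put $\eta=1/(2M+2)$. If $(1-\eta)s_j\le s(t)\le s_j$ and $j$ is large, then \eqref{Qprop} gives
\[
Q(t_j)-Q(t)\le\bigl(f(t_j)+\Lambda Q(t_j)\bigr)\eta s_j\le\frac{Q(t_j)}2.
\]
Hence
\begin{equation}\label{layer}
\frac{f(u)}{Q(u)}\le\frac{2M}{s_j}\qquad\text{where }(1-\eta)s_j\le v\le s_j.
\end{equation}

Let $v_0$ be a subsequential limit of $v(s_jx)/s_j$. It is $1$-Lipschitz and vanishes on $T$, and by \eqref{obst} we have $\Delta(v_0^2/2)\ge1$ outside $T$. Let $T_1$ be the open quadrant formed by the outer normals to the side of $T$ on which $\ell_1=0$. In $T_1$ the function $(\ell_1^2-v_0^2)/2$ is nonnegative and superharmonic, and it is at most $\ell_1^2/2$. By Hopf's lemma it vanishes, so $v_0=\ell_1$ in $T_1$. Letting $y\to\infty$ along one of the normals in the inequality $v_0(x)\ge v_0(y)-|x-y|$, we find that $v_0\ge\ell_1$ everywhere. In the same way $v_0\ge\ell_2$.

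By \eqref{veq} and \eqref{layer}, the rescaled functions are locally bounded in $W^{2,q}$, for every $q<\infty$, in the open set $\{1-\eta<v_0<1\}$. In this set we therefore have
\[
\Delta(v_0-\ell_1)\le2M(1-|Dv_0|^2)\le4M\,|D(v_0-\ell_1)|.
\]
By the strong maximum principle, the set $\{v_0=\ell_1\}$ is relatively open in the strip $\{1-\eta<\ell_1<1\}$. It is also relatively closed and nonempty, so it is the whole strip. This contradicts $v_0\ge\ell_2$, because $\ell_2$ is unbounded from above in the strip.

\smallskip
\emph{An example with a corner.} Let $f(t)=t\log^p(1/t)$ near the origin, with $p>2$. As $t\to0$,
\[
\psi(t)\simeq\log^{1-p/2}(1/t),\qquad\frac{f(t)}{\sqrt{2F(t)}}\simeq\log^{p/2}(1/t).
\]
So there is $\alpha>0$ such that $f/\sqrt{2F}\ge\psi^{-1-3\alpha}$ near the origin. Fix $\theta\in(0,\pi/4)$ and set
\[
\ell_\pm=x_2\cos\theta\pm x_1\sin\theta,\qquad m=\max\{\ell_+,\ell_-\}.
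\]
Let $U=\psi^{-1}$, and extend $U$ and $f$ by zero to $(-\infty,0]$. For small $R$, let $u$ solve $\Delta u=f(u)$ in $B_R$ with $u=U(m)$ on $\partial B_R$. This solution is unique, hence even in $x_1$. The functions $U(\ell_\pm)$ are also solutions, so by comparison $w=\psi(u)$ satisfies $m_+\le w\le R$. Moreover
\[
\Delta w=\frac{f(u)}{\sqrt{2F(u)}}(1-|Dw|^2)\qquad\text{in }\{w>0\}.
\]

We claim the following when $R$ is small. If $O\subset B_R$ is a disc of radius $r$ in which $w\le2r$, and if $x\in O$ satisfies $w(x)>0$, then there is $y\in\partial O$ with $w(y)>0$ and
\begin{equation}\label{step}
w(y)\ge w(x)+|y-x|-3r^{1+\alpha}.
\end{equation}
To see this, let $y$ maximize
\[
w(y)-(1-r^\alpha)\sqrt{|y-x|^2+r^{2+2\alpha}}
\]
over $\bar O$. Comparing with the value at $x$ gives $w(y)\ge w(x)>0$ and \eqref{step}. If $y$ were an interior point, we would have $|Dw(y)|\le1-r^\alpha$ and $\Delta w(y)\le2r^{-1-\alpha}$. The equation would then give $\Delta w(y)\ge(2r)^{-1-3\alpha}r^\alpha$, which is a contradiction for small $r$.

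Apply \eqref{step} with $O=B_R$. Since $m$ is $1$-Lipschitz, we get
\begin{equation}\label{near}
m\le w\le m+3R^{1+\alpha}\qquad\text{in }\{w>0\}.
\end{equation}
Thus $\{m<-3R^{1+\alpha}\}\cap B_R\subset Z\subset\{m\le0\}$. In particular, $\Gamma$ lies in the strip $\{|x_2|\le2R\tan\theta\}$ when $R$ is small, so it is as flat as we wish. There is also a point $x_0\in\Gamma$ on the $x_2$-axis with $|x_0|\le CR^{1+\alpha}$.

Put $\rho=R^{1+\alpha/2}$. The set $Z\cap B(x_0,\rho)$ has width at least $c\rho$. After rescaling $B_R$ to $B_2$, we see that (b) fails at $x_0$ for small $R$. So $x_0$ is of type (a).

Since $u\le\sqrt{2F(u)}\,w$, Theorem \ref{grad} gives $|Dw|\le1+Cw/R$ in $B_{R/2}$. Hence
\begin{equation}\label{upper}
w\le r(1+Cr/R)\qquad\text{in }\bar B(x_0,r),\ r\le\rho.
\end{equation}
Let $J$ be any positive integer, and let $\rho_j=2^{j-J}\rho$ for $0\le j\le J$. Apply \eqref{step} successively in the discs $B(x_0,\rho_j)$, starting from a point of $\{w>0\}$ very close to $x_0$. We obtain points $y_j=x_0+\rho_je_j$, with $|e_j|=1$, such that
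\[
w(y_0)\ge\rho_0-4\rho_0^{1+\alpha},\qquad w(y_j)\ge w(y_{j-1})+|y_j-y_{j-1}|-3\rho_j^{1+\alpha}.
\]
Here $|y_j-y_{j-1}|^2=\rho_{j-1}^2(1+2|e_j-e_{j-1}|^2)$. By induction $w(y_j)\ge\rho_j-C\rho_j^{1+\alpha}$, and comparison with \eqref{upper} then gives
\[
|e_j-e_{j-1}|^2\le C(\rho_j^\alpha+\rho_j/R).
\]
Summing, we find $|e_0-e_J|\le C(\rho^\alpha+\rho/R)^{1/2}$. On the other hand, \eqref{near} gives $m(e_J)\ge1-CR^{\alpha/2}$. So for small $R$, independently of $J$, the vector $e_0$ is close to $D\ell_+$ or to $D\ell_-$. In particular it makes an angle of at least $\theta/2$ with the $x_2$-axis.

As $J\to\infty$, the gradient bound shows that $\{u>0\}$ contains the disc with centre $y_0$ and radius $(1-o(1))\rho_0$. By symmetry it also contains the mirror image of this disc. A half-plane whose boundary passes through the origin cannot contain two unit discs with distinct centres on the unit circle. Therefore $\Gamma$ has no tangent line at $x_0$, and $x_0$ is a corner.
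\end{proof}

\end{document}
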